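\documentclass[11pt,leqno]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\HN}{\mathbb{H}^N}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\dis}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\leg}{length}

\title{Kleinian groups of small Hausdorff dimension are classical Schottky groups: a short proof,
uniform in rank and dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hou recently proved that an $r$-generated, torsion-free, non-elementary Kleinian group in
$\Isom(\HN)$ is classical Schottky when the Hausdorff dimension of its limit set is at most an
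explicit constant $\lambda_r<10^{-13}$, which tends to zero as $r$ grows. We give a short proof in
which $\lambda_r$ is replaced by any number less than $1/66$, for all $r$ and $N$. The Schottky
spheres are found by minimizing a Poincar\'e series along closed geodesics. Neither freeness nor
convex cocompactness needs to be known in advance, and there are no carrier graphs or changes of
generators. In an independent last section we also shorten the proof of Hou's bound $1/3$ for two
generators.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Theorem}
Let $N\ge2$. A Kleinian group is a discrete subgroup $\G$ of the full isometry group of the real
hyperbolic space $\HN$. Its limit set $\Lambda_\G\subset\mathbb{S}^{N-1}$ consists of the
accumulation points of an orbit $\G o$, and $\G$ is \emph{non-elementary} when there are at least
three such points. We write $\mathfrak{D}_\G$ for the Hausdorff dimension of $\Lambda_\G$, and
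$\delta_\G$ for the critical exponent of the Poincar\'e series $\sum_{\g\in\G}e^{-s\dis(o,\g o)}$.
The group is \emph{classical Schottky} if it has loxodromic generators $g_1,\dots,g_k$ for which
there are $2k$ pairwise disjoint closed round balls $B_i^\pm\subset\mathbb{S}^{N-1}$ with
\begin{equation}\label{pairing}
g_i\bigl(\mathbb{S}^{N-1}\setminus\inte B_i^-\bigr)=B_i^+\qquad(1\le i\le k).
\end{equation}

Phillips--Sarnak \cite{PS} for $N\ge4$, and Doyle \cite{Doyle} for $N=3$, showed that
$\mathfrak{D}_\G$ stays away from $N-1$ on classical Schottky groups. The converse problem, whether
small dimension forces a group to be classical, was treated for $N=3$ by Hou \cite{Hou2010},
\cite{Hou2020}. In arbitrary dimension, Hou \cite{HouII} proves that a torsion-free non-elementary
Kleinian group with $r\ge2$ generators is classical Schottky if $\mathfrak{D}_\G$ or $\delta_\G$ is
at most
\[
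\lambda_r=\frac1{2000(3r-3)\,[203(6r-1)]^{3r-3}}<10^{-13}.
\]
That proof starts from the theorem that such a group is free and convex cocompact, for which see
Liu--Wang \cite{LW} and Hou \cite{Hou2026}. It then analyzes a shortest carrier graph, scale by
scale, with the displacement inequality of \cite{Hou2001}. The dependence on $r$ comes from the
number of edges of the graph.

We use none of these tools, and obtain a bound that does not depend on $r$.

\begin{thm}\label{main}
A finitely generated, torsion-free, non-elementary Kleinian group $\G<\Isom(\HN)$ is classical
Schottky whenever
\[
\mathfrak{D}_\G<\frac1{66}\qquad\text{or}\qquad\delta_\G<\frac1{66}.
\]
\end{thm}

This contains the main theorem of \cite{HouII} (Theorem 1.1 there). We have not tried to optimize
the constant. For two generators Hou has a better constant (\cite{HouII}, Theorem 1.2), and we
include a short proof of that statement too.

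\begin{thm}[Hou]\label{main-2}
A two-generator, torsion-free, non-elementary Kleinian group $\G<\Isom(\HN)$ is classical Schottky
whenever $\mathfrak{D}_\G\le1/3$ or $\delta_\G\le1/3$.
\end{thm}

Beyond elementary hyperbolic geometry and covering spaces of graphs, the proof of Theorem \ref{main}
quotes only the Bishop--Jones inequality $\delta_\G\le\mathfrak{D}_\G$, which reduces the first
hypothesis to the second.

\subsection{Strategy of the proof}
We construct the invariant family of Schottky hyperplanes first, and read off the generators at the
end.

{\bf Step one:} On each axis of $\G$ we minimize a version of the Poincar\'e series. Seen from a
minimum point, the weight of the orbit is split equally by the hyperplane perpendicular to the axis,
and little of it lies near that hyperplane. We call such a point, with the direction of the axis, a
balanced vector.

{\bf Step two:} We compare two balanced vectors. If their base points are far apart, their
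hyperplanes are disjoint. If their base points are close, the geodesic of each crosses the
hyperplane of the other. Both facts come from one estimate, Lemma \ref{slab}.

{\bf Step three:} A maximal separated family of balanced vectors therefore gives disjoint
hyperplanes such that every axis crosses one of them. The group acts freely on the dual tree, and a
fundamental subtree gives (\ref{pairing}).

The weights in Step one are a variant of the orbit measures in Patterson's construction
\cite{Patterson}. The total mass of the Patterson--Sullivan density is used as a potential function
by Connell--McReynolds--Wang \cite{CMW}, who follow ideas of Besson--Courtois--Gallot, to bound
homological dimension. Hyperplanes perpendicular to an axis, and the passage from a tree of regions
to a Schottky domain, also occur in \cite{HouII}. The latter is the usual theory of free actions on
trees \cite{Serre}. The new ingredients are the balanced vectors and their comparison.

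\subsection{Organization of the paper}
Section \ref{sec-prelim} collects standard estimates. Steps one and two occupy Section
\ref{sec-balanced}, and Section \ref{sec-main} completes the proof of Theorem \ref{main}. Section
\ref{sec-two} proves Theorem \ref{main-2} and is not needed for Theorem \ref{main}.

\subsection{Notations}
Throughout, $\G$ is a torsion-free non-elementary Kleinian group and $o\in\HN$ is fixed.
\begin{itemize}
\item A bar denotes closure in $\ol{\HN}=\HN\cup\mathbb{S}^{N-1}$. Halfspaces are closed. An
isometry $g$ \emph{pairs} the halfspaces $H^-,H^+$ if $g(\HN\setminus\inte H^-)=H^+$. Their ideal
boundaries are then round balls related as in (\ref{pairing}).
\item A geodesic \emph{crosses} a hyperplane $P$ if it has points strictly on both sides of $P$. Its
ideal endpoints then lie in different components of $\ol{\HN}\setminus\ol P$.
\item $\ell(g)$ is the translation length of $g$. An \emph{axis} is the axis of a loxodromic element
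of $\G$.
\item For a unit tangent vector $v$ based at $x$, let $L_v$ be the oriented geodesic tangent to $v$,
and $P_v$ the hyperplane through $x$ perpendicular to $v$. For $p\in\HN$, let
$\rho_v(p)=\dis(p,L_v)$, and let $\tau_v(p)$ be the signed distance from $x$ to the orthogonal
projection of $p$ on $L_v$. Thus $P_v=\{\tau_v=0\}$.
\end{itemize}

\section{Preliminary Estimates}\label{sec-prelim}
\begin{thm}[Bishop--Jones \cite{BJ}; for all $N$ see \cite{DSU}, Theorem 1.2.1]\label{BJ}
The critical exponent of a non-elementary Kleinian group equals the Hausdorff dimension of its
conical limit set. In particular $\delta_\G\le\mathfrak{D}_\G$.
\end{thm}
So it is enough to prove Theorems \ref{main} and \ref{main-2} under the hypothesis on $\delta_\G$.

\begin{lem}\label{lox}
If $\delta_\G<1/2$, every nontrivial element of $\G$ is loxodromic.
\end{lem}
\begin{proof}
Point stabilizers are finite, hence trivial. A parabolic $g$ acts as a Euclidean isometry on a
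horosphere through $o$, so $\dis(o,g^no)\le2\log n+O(1)$. This would make the Poincar\'e series
diverge at $s=1/2$.
\end{proof}

\begin{lem}\label{geometry}
Let $v$ be a unit vector based at $x$.
\begin{enumerate}
\item[(a)] For every $p\in\HN$ we have $\dis(x,p)\le\rho_v(p)+|\tau_v(p)|\le\dis(x,p)+2$.
\item[(b)] The function $\tanh\tau_v$ extends continuously to $\ol{\HN}$. If $A$ is a halfspace at
distance $R>0$ from $x$, any two of its values on $\ol A$ differ by at most $4e^{-R}$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) follows from the triangle inequality and
\[
e^{\rho_v(p)+|\tau_v(p)|}\le4\cosh\rho_v(p)\cosh\tau_v(p)=4\cosh\dis(x,p)\le e^{\dis(x,p)+2}.
\]
For (b), use the Klein model centered at $x$. There $\tanh\tau_v(z)$ is the Euclidean coordinate
$z\cdot v$, and $\ol A=\{|z|\le1:z\cdot u\ge k\}$ with $|u|=1$ and $k=\tanh R$. On this set
$|z-ku|^2\le1-k^2$, so its Euclidean diameter is at most $2/\cosh R\le4e^{-R}$.
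\end{proof}

\section{Balanced Vectors and Cyclic Geometry}\label{sec-balanced}
In this section and the next, $s=1/66$ and $\delta_\G<s$. For a unit vector $v$ and a set
$A\subset\HN$, put
\[
w_v(p)=e^{-s(\rho_v(p)+|\tau_v(p)|)},\qquad U(v)=\sum_{p\in\G o}w_v(p),\qquad
m_v(A)=\frac1{U(v)}\sum_{p\in A\cap\G o}w_v(p).
\]
By Lemma \ref{geometry}(a) the series $U$ converges locally uniformly, and $m_v$ is a probability
measure. We call $v$ \emph{balanced} if
\begin{equation}\label{balanced}
m_v\{\tau_v>h\}\ge\tfrac12e^{-2sh}\quad\text{and}\quad m_v\{\tau_v<-h\}\ge\tfrac12e^{-2sh}
\qquad\text{for all }h\ge0.
\end{equation}
If $v$ is balanced, so are $-v$ and $\g v$ for every $\g\in\G$.

\begin{lem}\label{exist}
Every axis has a balanced tangent vector.
\end{lem}
\begin{proof}
The function $U$ is continuous and $\G$-invariant, so it is periodic along the axis. Let $v$
minimize it among the unit vectors tangent to the axis. Write $\tau=\tau_v$ and
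$q(h)=m_v\{\tau>h\}$. Sliding $v$ a signed distance $t$ along the axis gives a vector $v_t$ with
$\rho_{v_t}=\rho_v$ and $\tau_{v_t}=\tau-t$. For $h\ge0$ and every real $t$,
\[
|\tau-t|-|\tau|\ge
\begin{cases}
-t&\text{if }\tau>h,\\
t-2h&\text{if }0<\tau\le h,\\
t&\text{if }\tau\le0.
\end{cases}
\]
Therefore
\[
1\le\frac{U(v_t)}{U(v)}\le q(h)\,e^{st}+\Bigl[\bigl(q(0)-q(h)\bigr)e^{2sh}+1-q(0)\Bigr]e^{-st}.
\]
Since $\inf_t(\alpha e^{st}+\beta e^{-st})=2\sqrt{\alpha\beta}$ for $\alpha,\beta\ge0$, we get
\[
4q(h)\Bigl[\bigl(q(0)-q(h)\bigr)e^{2sh}+1-q(0)\Bigr]\ge1.
\]
At $h=0$ this forces $q(0)=1/2$. For general $h$, with $y=2q(h)\le1$, it then reads
$(1-y)(ye^{2sh}-1)\ge0$. Hence $y\ge e^{-2sh}$, which is the first inequality in (\ref{balanced}).
The second follows because $-v$ is also a minimizer.
\end{proof}

By (\ref{balanced}), a balanced vector gives little mass to the slab $\{|\tau_v|\le h\}$ unless $h$
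is large. So a thin slab cannot contain the mass lying ahead of another balanced vector.

\begin{lem}\label{slab}
Let $v,v'$ be balanced vectors whose base points are at distance $d$. If
$\{\tau_{v'}>1\}\subset\{|\tau_v|\le h\}$, then
\[
h\ge\frac{33}2\,e^{-(d+3)/33}.
\]
\end{lem}
\begin{proof}
By Lemma \ref{geometry}(a), the ratio $w_v/w_{v'}$ lies between $e^{-s(d+2)}$ and $e^{s(d+2)}$.
Hence $m_v\ge e^{-2s(d+2)}m_{v'}$. Applying (\ref{balanced}) to both vectors,
\[
2sh\ge1-e^{-2sh}\ge m_v\{|\tau_v|\le h\}\ge e^{-2s(d+2)}m_{v'}\{\tau_{v'}>1\}
\ge\tfrac12e^{-2s(d+3)}.\qedhere
\]
\end{proof}

\begin{lem}\label{far}
Let $v,v'$ be balanced vectors based at $x,x'$, with $d=\dis(x,x')\ge4$. Then
$\ol{P_v}\cap\ol{P_{v'}}=\emptyset$ and $\dis(x',P_v)\ge d/2$.
\end{lem}
\begin{proof}
The perpendicular bisector of $[x,x']$ bounds halfspaces $A\ni x$ and $A'\ni x'$. Put
$\varepsilon=4e^{-d/2}<0.6$. By Lemma \ref{geometry}(b), $\tanh\tau_{v'}$ varies by at most
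$\varepsilon<2\tanh1$ on $A$. So $A$ misses one of the sets $\{\pm\tau_{v'}>1\}$. Replacing $v'$ by
$-v'$ if necessary, we have $\{\tau_{v'}>1\}\subset A'$.

Suppose that $\ol{P_v}$ meets $\ol{A'}$. Then Lemma \ref{geometry}(b) gives
$|\tanh\tau_v|\le\varepsilon$ on $A'$, and so $|\tau_v|\le2\varepsilon=8e^{-d/2}$ on $A'$. This
contradicts Lemma \ref{slab}, since $d/2>(d+3)/33$. Thus $\ol{P_v}$ misses $\ol{A'}$, and by
symmetry $\ol{P_{v'}}$ misses $\ol A$. Both assertions follow.
\end{proof}

\begin{lem}\label{near}
Let $v,v'$ be balanced vectors based at $x,x'$, with $\dis(x,x')\le8$. Then $L_v$ crosses $P_{v'}$
and $\dis(x',L_v)<2$.
\end{lem}
\begin{proof}
Suppose that $\tanh\tau_{v'}\le1/2$ on all of $L_v$. The two halfspaces $\{\pm\tau_v\ge11\}$ meet
$L_v$ and are at distance at least $3$ from $x'$. By Lemma \ref{geometry}(b), on both of them
\[
\tanh\tau_{v'}\le\tfrac12+4e^{-3}<\tfrac34<\tanh1.
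\]
Hence $\{\tau_{v'}>1\}\subset\{|\tau_v|\le11\}$. This contradicts Lemma \ref{slab}, since
$\frac{33}2e^{-1/3}>11$.

So $\tanh\tau_{v'}$ takes a value above $1/2$ on $L_v$. Using $-v'$, it also takes a value below
$-1/2$. In particular $L_v$ crosses $P_{v'}$. If $R=\dis(x',L_v)>0$, then $L_v$ lies in a halfspace
at distance $R$ from $x'$. Lemma \ref{geometry}(b) gives $4e^{-R}>1$, so $R<2$.
\end{proof}

Call an axis \emph{short} if it is the axis of some $g\in\G$ with $\ell(g)<4$.

\begin{lem}\label{short}
If $v$ is a balanced vector tangent to a short axis $L$, then $\ol{P_v}\cap\g\ol{P_v}=\emptyset$ for
every $\g\in\G\setminus\{1\}$.
\end{lem}
\begin{proof}
Let $x$ be the base point of $v$, and let $g$ have axis $L$ and $\ell(g)<4$. By Lemma \ref{far} we
may assume $\dis(x,\g x)<4$. Every point of $L$ is within $2$ of the base point of some $g^jv$. So by
Lemma \ref{near}, if the base point of a balanced vector is within $6$ of $L$, then it is within $2$
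of $L$.

The points $\g g^kx$, $k\in\mathbb{Z}$, are base points of balanced vectors. Consecutive ones are
less than $4$ apart, and $\g x$ is within $4$ of $L$. By induction in both directions, all of them
are within $2$ of $L$. They converge to the two endpoints of $\g L$, so $\g L=L$. As $\g$ fixes no
point, it translates along $L$, and $\g P_v=\{\tau_v=t\}$ for some $t\ne0$. Distinct level sets of
$\tanh\tau_v$ have disjoint closures.
\end{proof}

\section{Classical in Arbitrary Rank}\label{sec-main}
\begin{prop}\label{walls}
There is a locally finite $\G$-invariant family of hyperplanes, with pairwise disjoint closures in
$\ol{\HN}$, such that every axis crosses at least one of them.
\end{prop}
\begin{proof}
For each axis $L$ choose a balanced tangent vector by Lemma \ref{exist}. Denote its base point by
$x_L$ and its perpendicular hyperplane by $P_L$. Call a set of axes \emph{separated} if
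$\dis(\G x_K,\G x_L)\ge4$ for any two distinct members $K,L$. Choose a maximal separated set
$\mathcal{S}_0$ of short axes, and enlarge it to a maximal separated set $\mathcal{S}$ of axes. The
hyperplanes $\g P_L$, with $\g\in\G$ and $L\in\mathcal{S}$, will be called \emph{walls}.

\emph{Every axis $K$ crosses a wall.} By maximality, $\dis(x_K,\g x_L)<4$ for some $\g\in\G$ and
$L\in\mathcal{S}$. By Lemma \ref{near}, $K$ crosses $\g P_L$. If $K$ is short, we can take
$L\in\mathcal{S}_0$.

\emph{The closures are disjoint.} For walls coming from different members of $\mathcal{S}$ this is
Lemma \ref{far}. Suppose that $\ol{P_L}$ meets $\g\ol{P_L}$, where $L\in\mathcal{S}$ and $\g\ne1$.
By Lemma \ref{short}, $L\notin\mathcal{S}_0$. By Lemma \ref{far}, $\dis(x_L,\g x_L)<4$, so the axis
of $\g$ is short and crosses a wall $W$ coming from $\mathcal{S}_0$. The connected set
$\bigcup_{k\in\mathbb{Z}}\g^k\ol{P_L}$ misses $\ol W$ by the first case. But it accumulates at both
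fixed points of $\g$, which $\ol W$ separates. This is a contradiction.

\emph{The family is locally finite.} Since $\G$ is discrete and $\mathcal{S}$ is separated, a
bounded set contains $\g x_L$ for only finitely many pairs $(\g,L)\in\G\times\mathcal{S}$. Fix one
such point $x_0$. By Lemma \ref{far}, $\dis(x_0,\g P_L)\ge\frac12\dis(x_0,\g x_L)$ for all but
finitely many pairs. So each ball about $x_0$ meets only finitely many walls.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{BJ} we have $\delta_\G<1/66$, so Proposition \ref{walls} applies. Let $T$ be the
graph whose vertices are the components of the complement of the walls, and whose edges are the
walls. It is connected by local finiteness, and each edge separates it, so it is a tree.

Let $\g\ne1$. By Lemma \ref{lox} it is loxodromic, so its axis crosses a wall. Every
$\langle\g\rangle$-orbit in $\HN$ then has points on both sides of that wall, and $\g$ fixes no
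vertex of $T$. Applied to $\g^2$, this shows that $\g$ inverts no edge. Hence $T\to T/\G$ is a
universal covering with deck group $\G$.

Lift a spanning tree of $T/\G$ to a subtree $S\subset T$. The edges outside the spanning tree
correspond to a free basis $g_1,\dots,g_k$ of $\G$, which is finite because $\G$ is finitely
generated. Exactly $2k$ edges leave $S$: for each $i$, an edge $W_i^+$ joining $S$ to $g_iS$, and the
edge $W_i^-=g_i^{-1}W_i^+$ joining $S$ to $g_i^{-1}S$. Let $H_i^\pm$ be the halfspace bounded by the
wall $W_i^\pm$ on the side away from $S$. Then $g_i$ pairs $H_i^-$ with $H_i^+$.

These $2k$ halfspaces correspond to disjoint branches of $T$, so their interiors are disjoint. Their
bounding walls have disjoint closures, so the sets $\ol{H_i^\pm}$ are pairwise disjoint. Their ideal
boundaries are the balls required in (\ref{pairing}).
\end{proof}

\section{Classical in Rank Two}\label{sec-two}
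In this section $\G$ has two generators and $\delta_\G\le1/3$. By Lemma \ref{lox}, each $g\ne1$ has
an axis, which we denote by $L_g$. The argument is a shortened form of Hou's \cite{HouII}. The
treatment of two short generators and the inequality (\ref{overlap}) are his. We start from an almost
shortest basis element and use the common perpendicular of $L_a$ and $bL_a$, which replaces his two
Nielsen reductions and his pole estimates.

The first lemma is a special case of results of Liu--Wang \cite{LW}, and of Pankka--Souto \cite{PaS}
when $\mathfrak{D}_\G<1$. The proof follows the idea of \cite{LW}.

\begin{lem}\label{free}
The group $\G$ is free of rank two.
\end{lem}
\begin{proof}
In the Poincar\'e ball centered at $o$ we have $|\g o-\g go|\le Ce^{-\dis(o,\g o)}$ for all $\g\in\G$
and each of the two generators $g$. Choose a linear function $f$ taking values $\alpha<\beta$ at two
limit points. As $\delta_\G<1$, the sum of $|f(\g o)-f(\g go)|$ over the edges of the Cayley graph is
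finite. So for almost every $c\in(\alpha,\beta)$, only finitely many edges join the infinite set
$\{\g:f(\g o)<c\}$ to its infinite complement. Thus $\G$ has more than one end.

By Stallings' theorem \cite{Stallings}, a finitely generated torsion-free group with more than one
end is infinite cyclic or a nontrivial free product. By Grushko's theorem \cite{LS}, the least number
of generators is additive under free products. Hence $\G\cong\mathbb{Z}*\mathbb{Z}$.
\end{proof}

For $0<h\le2$ put $\Phi(h)=\frac32\log(4/h)$. Since $y^{3/2}-y^{-3/2}>y$ for $y=4/h\ge2$, we have
\begin{equation}\label{Phi}
\sinh\Phi(h)>2/h.
\end{equation}
The next lemma is a weighted word count, of the kind used in \cite{HouII} to prove the displacement
inequality of \cite{Hou2001}.

\begin{lem}\label{count}
Let $a,b$ be a free basis of $\G$.
\begin{enumerate}
\item[(a)] If $\ell(a),\ell(b)\le2$, then $\dis(L_a,L_b)\ge\Phi(\ell(a))+\Phi(\ell(b))$.
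\item[(b)] If $\ell(a)\le4$, then $\dis(L_a,bL_a)\ge2\Phi(\ell(a)/2)$.
\end{enumerate}
\end{lem}
\begin{proof}
Take distinct points $p\in L_a$ and $q$, with $q\in L_b$ in case (a) and $q\in bL_a$ in case (b). Let
$D=\dis(p,q)$. We form a metric graph by attaching an edge $E$ of length $D$ to one or two circles.
In case (a), $E$ joins $p\in L_a/\langle a\rangle$ to $q\in L_b/\langle b\rangle$. In case (b), it
joins the points $p$ and $b^{-1}q$ of $L_a/\langle a\rangle$. Sending $E$ to $[p,q]$ gives a length
preserving map from the graph to $\HN/\G$ that is an isomorphism on fundamental groups. Distinct
reduced paths from $p$ to a given vertex therefore lift to paths ending at distinct points of one
orbit. So for $\sigma>1/3$, the sum of $e^{-\sigma\leg(c)}$ over reduced edge paths $c$ starting at
$p$ is finite.

Between two successive passages through $E$, a reduced path runs along a circle, of length $\ell$
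say. Put $Z(h)=2\sum_{j\ge1}e^{-\sigma jh}=2/(e^{\sigma h}-1)$. The runs returning to the same end of
$E$ have total weight $Z(\ell)$. In case (b) there are also runs to the other end. Their lengths are
$j\ell+t$ and $(j+1)\ell-t$ for $j\ge0$, with a fixed $t\in[0,\ell)$. By convexity their total weight
is at least $2\sum_{j\ge0}e^{-\sigma(j+1/2)\ell}$, so all runs together weigh at least $Z(\ell/2)$.

Let $(h_1,h_2)$ be $(\ell(a),\ell(b))$ in case (a), and $(\ell(a)/2,\ell(a)/2)$ in case (b). The
paths with $2j+1$ passages through $E$ contribute at least
$e^{-\sigma D}\bigl(Z(h_1)Z(h_2)e^{-2\sigma D}\bigr)^j$. Hence $Z(h_1)Z(h_2)<e^{2\sigma D}$. Now let
$\sigma\downarrow1/3$, and use $e^{h/3}-1\le h/2$ for $0\le h\le2$. We get $e^{2D/3}\ge16/(h_1h_2)$,
that is, $D\ge\Phi(h_1)+\Phi(h_2)$.
\end{proof}

We now work in the hyperboloid model, with Lorentz form $\langle\cdot,\cdot\rangle$. Let $L$ be a
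geodesic, $p\in L$, and $u$ a unit vector orthogonal to the linear span of $L$. Cutting the ray from
$p$ in the direction $u$ perpendicularly at distance $R>0$ gives the halfspace
\[
H(p,u,R)=\{z\in\HN:\langle z,n\rangle\ge0\},\qquad n=\sinh R\,p+\cosh R\,u.
\]

\begin{lem}\label{project}
\begin{enumerate}
\item[(a)] The orthogonal projection of $H(p,u,R)$ to $L$ lies within $1/\sinh R$ of $p$.
\item[(b)] If a set $Y\subset\HN$ projects into a segment of $L_g$ of length less than $\ell(g)$,
then $g$ pairs two halfspaces whose closures are disjoint from each other and from $\ol Y$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $z=\cosh\rho\,p'+\sinh\rho\,u'$, where $p'\in L$ is the projection of $z$ and $u'$ is a unit
vector orthogonal to $L$. Let $t=\dis(p,p')$. Then $\langle z,n\rangle\ge0$ implies
$\cosh t\le\coth R$, so $t\le\sinh t\le1/\sinh R$. For (b), place the segment in the interior of one
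of length $\ell(g)$, and take the outer halfspaces perpendicular to $L_g$ at its two ends.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-2}]
By Lemma \ref{free} we can choose a free basis $a,b$ such that $\ell=\ell(a)$ satisfies
\begin{equation}\label{minimal}
\ell(g)\ge\ell-0.01\quad\text{for every member $g$ of a free basis of $\G$}.
\end{equation}
Let $2R=\dis(L_a,bL_a)$. Given $p\in L_a$ and $q\in bL_a$, there is an integer $k$ such that
$(ba^k)^{-1}q\in L_a$ is within $\ell/2$ of $p$. Then $\ell(ba^k)\le\ell/2+\dis(p,q)$, so
(\ref{minimal}) gives $2R\ge\ell/2-0.01$. For $\ell>4$ this implies $\sinh R>1$. Together with Lemma
\ref{count}(b) and (\ref{Phi}) for $\ell\le4$, we obtain in all cases
\[
\sinh R>4/\ell.
\]

Let $[p,q]$ now be the common perpendicular of $L_a$ and $bL_a$. Replace $b$ by $ba^k$ as above, so
that $p'=b^{-1}q\in L_a$ satisfies $t=\dis(p,p')\le\ell/2$. The segments $[p,q]$ and $[p',b^{-1}p]$
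leave $L_a$ orthogonally, in directions $u$ and $u'$. The element $b$ pairs $H'=H(p',u',R)$ with
$H=H(p,u,R)$. By Lemma \ref{project}(a), $H\cup H'$ projects into a segment of $L_a$ of length
$t+2/\sinh R<\ell$. If the ideal balls of $H$ and $H'$ are disjoint, Lemma \ref{project}(b) supplies
the two balls for $a$, and $\G$ is classical.

Suppose instead that these ideal balls meet, and let $n,n'$ be the normals of $H,H'$. Some future
null vector has nonnegative product with $n+n'$, whereas $\langle p,n+n'\rangle<0$. So $n+n'$ is not
timelike, which means $\langle n,n'\rangle\ge-1$. The midpoints $y=\cosh R\,p+\sinh R\,u$ and
$y'=\cosh R\,p'+\sinh R\,u'$ satisfy $by'=y$. Expanding the inner products gives
\begin{equation}\label{overlap}
\cosh\ell(b)\le-\langle y,y'\rangle=\cosh t+\langle u,u'\rangle-\langle n,n'\rangle
\le\cosh(\ell/2)+2.
\end{equation}
For $\ell\ge2$ we have $\cosh(\ell-0.01)-\cosh(\ell/2)\ge\cosh1.99-\cosh1>2$. So (\ref{minimal}) and
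(\ref{overlap}) force $\ell<2$, and then (\ref{overlap}) gives $\ell(b)<2$.

By Lemma \ref{count}(a), some hyperplane cuts the common perpendicular of $L_a$ and $L_b$
orthogonally, at distance at least $\Phi(\ell(a))$ from $L_a$ and at least $\Phi(\ell(b))$ from
$L_b$. By Lemma \ref{project}(a) and (\ref{Phi}), its side containing $L_b$ projects into a segment
of $L_a$ shorter than $\ell(a)$. The same holds with $a$ and $b$ exchanged. Lemma \ref{project}(b)
now gives two disjoint balls paired by $a$ strictly on one side of the hyperplane, and two paired by
$b$ strictly on the other. So $\G$ is classical in this case as well.
\end{proof}

\end{document}
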